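\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}

\title{Polynomial Bounds for the Regularity of an Ideal from a Fraction of its Syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I$ be a homogeneous ideal in a polynomial ring $S$ in $n$ variables, and suppose that the first $k<n$ steps of the resolution of $S/I$ are generated in degrees at most $t$. We show that the regularity of $S/I$ is less than $(n^3t)^{(1+1/k)^{n-k-1}}$. For $n\geq k+3$ we also show that the logarithm of the best possible exponent is within a constant factor of $(n-k)/k$. Thus the first $k$ steps bound the regularity by a polynomial independent of $n$ if and only if $k/n$ stays away from zero. Our examples come from products of elliptic curves. They also show that the weak convexity inequality of Eisenbud, Huneke and Ulrich fails without its hypothesis on dimension, and they answer a question of Constantinescu, Kahle and Varbaro on ideals with linear syzygies.
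\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $K$, and let $I$ be a nonzero proper homogeneous ideal of $S=K[x_1,\ldots,x_n]$. For a finitely generated graded module $M$, write $t_i(M)$ for the largest degree of a generator of the $i$th free module in its minimal resolution (or $-\infty$ if that module is zero). Then $\reg M=\max_i\,(t_i(M)-i)$. We abbreviate $t_i(S/I)$ to $t_i$. In terms of the generators alone one has
\begin{equation}\label{classical}
\reg I\leq (2t_1)^{2^{n-2}}\qquad(n\geq2),
\end{equation}
by work of Galligo and Giusti in characteristic zero (see \cite{BM}) and of Caviglia and Sbarra \cite{CS} in general. The examples of Mayr and Meyer show that a doubly exponential bound cannot be avoided \cite{MM,BSt,Yap}.

In those examples the enormous degree is already visible in $t_2$. It is therefore natural to ask how much of a resolution one must see before the rest is under control. Using Boij-S\"oderberg theory, McCullough \cite{Mc12} proved that half is enough: with $h=\lceil n/2\rceil$,
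\begin{equation}\label{half}
\reg(S/I)\leq t_1+\cdots+t_h+\frac{t_1\cdots t_h}{(h-1)!}.
\end{equation}
The degree of this polynomial grows with $n$. With fewer than half of the steps, we know of no improvement on \eqref{classical} that is valid for all ideals.

To make the problem precise, put $\tau_k=\max\{t_1,\ldots,t_k\}$. Let $\rho(n,k)$ be the infimum of the exponents $\rho\geq0$ for which there is a constant $C=C(n,k,\rho)$ with
\[
\reg(S/I)\leq C\,\tau_k^{\,\rho}\quad\text{for all } I\subset S.
\]
In this paper we determine $\log\rho(n,k)$ up to an absolute constant factor. The upper bound is the following.

\begin{Theorem}\label{Upper}
Let $1\leq k<n$ and suppose that $t_i\leq r+i$ for $0\leq i\leq k$. Then
\[
\reg(S/I)<\bigl(n^3(r+1)\bigr)^{(1+1/k)^{n-k-1}}.
\]
\end{Theorem}

One can always take $r=\tau_k-1$. For $k=1$ the exponent is that of \eqref{classical}. For $k=\lceil n/2\rceil$ it is less than $2.72$, where \eqref{half} has $\lceil n/2\rceil$. Our second result says that the exponent has the correct shape.

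\begin{Theorem}\label{Lower}
Let $k\geq1$ and $n\geq k+3$. For every integer $\ell\geq1$ with $\ell(k+1)\leq n-2$,
\begin{equation}\label{lowereq}
\rho(n,k)\geq 1+2^{\ell-1}\,\frac{n-1-\ell(k+1)}{k}.
\end{equation}
Together with Theorem \ref{Upper}, this gives
\[
\frac{1}{18}\cdot\frac{n-k}{k}\ \leq\ \log\rho(n,k)\ \leq\ \frac{n-k}{k}.
\]
\end{Theorem}

In particular, doubly exponential regularity can remain hidden for any fixed number of steps. Taken together, the two theorems answer the question above.

\begin{Corollary}\label{Fraction}
For each $n\geq2$ choose $k(n)$ with $1\leq k(n)<n$. There is a single polynomial $f$ such that $\reg(S/I)\leq f(\tau_{k(n)})$ for all $n$ and all $I$ if and only if $\inf_n k(n)/n>0$.
\end{Corollary}

The hypothesis $n\geq k+3$ is needed in Theorem \ref{Lower}. McCullough \cite{Mc21} bounds the regularity linearly in terms of the first $\operatorname{pd}(S/I)-\operatorname{codim}I$ steps. After removing a common factor from $I$, this gives a linear bound whenever $k\geq n-2$. Theorem \ref{Lower} shows that there is no linear bound in any other case. We do not determine $\rho(n,k)$ exactly. When $n$ is much larger than $k$, our bounds are roughly $2^{n/(k+1)}$ and $(1+1/k)^n$. For $k=1$ this is the existing gap between Yap's examples \cite{Yap} and \eqref{classical}.

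A related linear inequality is the \emph{weak convexity} $t_n\leq t_p+t_{n-p}$, proved by Eisenbud, Huneke and Ulrich \cite{EHU} when $\dim S/I\leq1$. It has been asked whether the hypothesis on dimension can be dropped (see \cite{Mc12,McS}). It cannot, even at the cost of a constant factor.

\begin{Corollary}\label{Convexity}
If $3\leq p\leq n-3$, then the ratio $t_n/(t_p+t_{n-p})$ is unbounded on the ideals $I\subset S$ with $\operatorname{depth}S/I=0$.
\end{Corollary}

When more than half of the resolution is known and $r$ is small, the dependence on $n$ in Theorem \ref{Upper} can be much improved.

\begin{Theorem}\label{MoreThanHalf}
Let $k<n\leq2k$ and suppose that $t_i\leq r+i$ for $0\leq i\leq k$. Then
\[
\reg(S/I)\leq r+k\left(\binom{r+n-1}{r}^{1/(2k-n+1)}-1\right).
\]
\end{Theorem}

To illustrate, say that $I$ has property $N_k$ if it is generated by quadrics and $t_i\leq i+1$ for $i\leq k$. A monomial ideal with property $N_2$ has regularity $O(\log n)$, by a theorem of Dao, Huneke and Schweig \cite{DHS}. Constantinescu, Kahle and Varbaro \cite{CKV} asked whether, for arbitrary ideals with property $N_2$, the regularity can grow as fast as $n$. It can grow faster than every polynomial.

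\begin{Corollary}\label{Quadrics}
Let $g(n,k)$ be the largest value of $\reg(S/I)$ over the ideals $I\subset S$ with property $N_k$, and fix $\epsilon>0$.
\begin{enumerate}
\item If $k\geq(\frac12+\epsilon)n$, then $g(n,k)=O(\log n)$.
\item If $k\geq\epsilon n$, then $g(n,k)\leq(2n^3)^{\exp(1/\epsilon)}$.
\item For each fixed $k$ there is $\eta>0$ such that $g(n,k)\geq2^{n^\eta}$ for all large $n$.
\end{enumerate}
\end{Corollary}

Our starting point is the method by which Erman \cite{Er} and Boocher and Wigglesworth \cite{BW} bound Betti numbers from below. One decomposes the Betti diagram into pure diagrams, fixes one entry, and moves every other degree to its extreme position. In Section \ref{Basics} we move the degrees so as to bound the last entry of the bottom row from above, as McCullough does in \cite{Mc12}. This proves Theorem \ref{MoreThanHalf}. It also singles out an extremal pure diagram, in which a jump of size $L$ after $k$ linear steps costs $\binom{L+k}{k}$ generators.

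The numerical estimate gives no bound once $n>2k$, but its extremal diagram governs both main theorems. For Theorem \ref{Upper} we cut by hyperplanes as in \cite{BM,CS}. This destroys the exactness of the resolution, so we show by a separate argument that the cost $\binom{L+k}{k}$ persists for complexes. For Theorem \ref{Lower} we iterate the extremal diagram, squaring the size of the jump with every $k+1$ new variables. Section \ref{Reduction} reduces the results above to these two statements, which are proved in Sections \ref{ProofTail} and \ref{ProofModules}.

\section{Boij-S\"oderberg Estimates}\label{Basics}

All modules are finitely generated and graded, and $\mm$ denotes the homogeneous maximal ideal. The following example is the one to keep in mind.

\begin{Example}\label{Model}
Let $S=K[x,y,z]$ and let $W$ be the graded dual of $S/\mm^3$, shifted so as to be generated in degree $0$. Its Betti diagram is
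\[
\begin{array}{c|cccc}
 &0&1&2&3\\ \hline
0&6&15&10&-\\
1&-&-&-&-\\
2&-&-&-&1
\end{array}
\]
and its regularity cannot be seen in the first two steps. More generally, in $k+1$ variables the dual $W$ of $S/\mm^{L+1}$ has a pure resolution with degrees $(0,1,\ldots,k,k+1+L)$. It has $\binom{L+k}{k}$ generators, its socle lies in degree $L$, and $\dim_KW_{L-e}=\binom{e+k}{k}$ for $0\leq e\leq L$.
\end{Example}

For a degree sequence $D\colon 0=d_0<d_1<\cdots<d_p$, the normalized pure diagram $B(D)$ has the entry
\[
\pi_i(D)=\prod_{1\leq j\leq p,\ j\neq i}\frac{d_j}{|d_j-d_i|}
\]
in homological degree $i$ and internal degree $d_i$, and zeros elsewhere. Note that $\pi_0(D)=1$.

\begin{Theorem}[Eisenbud-Schreyer \cite{ES}, Boij-S\"oderberg \cite{BS}]\label{BSThm}
The Betti diagram of an $S$-module $M$ generated in degree $0$ is a finite sum $\sum\lambda_DB(D)$, where the $\lambda_D$ are positive rational numbers and each $D$ has $p\leq n$. In particular $\sum\lambda_D=\beta_0(M)$.
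\end{Theorem}

\begin{Proposition}\label{PureBound}
Let $1\leq k<n$, and let $M$ be an $S$-module with $t_i(M)\leq r+i$ for $0\leq i\leq k$. If $L=\reg M-r$ is positive, then
\[
\binom{L+k}{k}\leq\binom{L+n-k-1}{n-k-1}\dim_KM_r.
\]
\end{Proposition}

\begin{proof}
Since $M/M_{\geq r}$ has regularity less than $r$, the modules $M$ and $M_{\geq r}$ have the same Betti numbers $\beta_{i,d}$ for $d>r+i$. Replacing $M$ by $M_{\geq r}(r)$, we may assume that $r=0$ and that $M$ is generated in degree $0$.

Let $p$ be the largest index with $\beta_{p,p+L}(M)\neq0$, so that $k<p\leq n$. Suppose that $D$ occurs in the decomposition of $M$ and contributes to this entry. Then $d_p=p+L$, and $D$ ends with $d_p$ by the choice of $p$. Moreover $d_i=i$ for $i\leq k$, and $d_i\leq L+i$ for $k<i<p$. Each factor $d_i/(d_p-d_i)$ of $\pi_p(D)$ increases with $d_i$. Hence $\pi_p(D)\leq\pi_p(D^*)$, where
\[
D^*=(0,1,\ldots,k,\ L+k+1,\ldots,L+p).
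\]
Writing $c=p-k-1$, we find
\[
\pi_p(D^*)=\frac{k!\,(L+c)!}{(L+p-1)!}\cdot\frac{(L+p-1)!}{(L+k)!\,c!}=\binom{L+c}{c}\Big/\binom{L+k}{k}.
\]
Theorem \ref{BSThm} now gives $1\leq\beta_{p,p+L}(M)\leq\pi_p(D^*)\dim_KM_0$. The result follows because $c\leq n-k-1$.
\end{proof}

For $n=k+1$ the inequality reads $\binom{L+k}{k}\leq\dim_KM_r$, with equality in Example \ref{Model}. For $n>2k$ it places no restriction on $L$, which explains the appearance of one half in \eqref{half}. The next theorem says that in any number of variables, and even without exactness, the finite length part of a module ends no more thinly than Example \ref{Model} does.

\begin{Theorem}\label{Tail}
Let $C\colon C_0\leftarrow C_1\leftarrow\cdots$ be a finite complex of graded free modules over a polynomial ring $T$ in $j\geq1$ variables. Suppose that $H_i(C)$ has finite length for all $i>0$. Put $Q=H_0(C)$, and suppose that $N=H^0_\mm(Q)$ is nonzero, with top degree $z$.
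\begin{enumerate}
\item If $C_j$ is generated in degrees at most $a+j$, then $z\leq a$.
\item Let $1\leq k<j$. If $C_k$ is generated in degrees at most $a+k$ and $\reg(Q/N)\leq a$, then
\[
\dim_KN_{z-e}\geq\binom{e+k}{k}\quad\text{for all integers $e$ with }1\leq e\leq\frac{z-a}{j-k}.
\]
\end{enumerate}
\end{Theorem}

In Example \ref{Model}, about $s^k$ generators produce a socle element of degree $s$. The second theorem iterates this.

\begin{Theorem}\label{Modules}
Let $k,\ell\geq1$ and $s\geq k+2$ be integers. Over a polynomial ring in $\ell(k+1)$ variables there is a module $W$ such that
\begin{enumerate}
\item $W$ is generated by at most $(4k+4)^{k\ell}s^k$ elements of degree $0$;
\item $t_i(W)\leq i$ for $0\leq i\leq k$;
\item $W$ has a nonzero socle element of degree at least $s^{2^{\ell-1}}-k-2$.
\end{enumerate}
\end{Theorem}

\section{Reduction to Theorems \ref{Tail} and \ref{Modules}}\label{Reduction}

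Here we assume Theorems \ref{Tail} and \ref{Modules} and derive the results of the introduction.

\subsection{Proofs of Theorems \ref{MoreThanHalf} and \ref{Upper}}

\begin{proof}[Proof of Theorem \ref{MoreThanHalf}]
We may assume that $L=\reg(S/I)-r$ is positive. By Proposition \ref{PureBound},
\[
\Bigl(1+\frac Lk\Bigr)^{2k-n+1}\leq\prod_{i=n-k}^{k}\Bigl(1+\frac Li\Bigr)=\binom{L+k}{k}\Big/\binom{L+n-k-1}{n-k-1}\leq\binom{r+n-1}{r}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Upper}]
For $0\leq j\leq n$ set $S_j=S/(x_{j+1},\ldots,x_n)$ and $Q_j=S_j/IS_j$. After a general change of coordinates, multiplication by $x_j$ on $Q_j$ has a kernel of finite length for every $j\geq1$. Define
\[
N_j=H^0_\mm(Q_j),\qquad\nu_j=\dim_KN_j,\qquad a_j=\max\{r,\reg Q_0,\ldots,\reg Q_j\}.
\]
Thus $\nu_0=1$ and $a_0=r\geq0$.

We first recall the standard comparison of $Q_j$ with $Q_{j-1}$, as in \cite{CS}. The variable $x_j$ is a nonzerodivisor on $Q_j'=Q_j/N_j$, so the sequence
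\[
0\to N_j/x_jN_j\to Q_{j-1}\to Q_j'/x_jQ_j'\to0
\]
is exact. Its first term has finite length. Therefore
\begin{equation}\label{sat}
\reg Q_j'=\reg(Q_j'/x_jQ_j')\leq\reg Q_{j-1}\leq a_{j-1},
\end{equation}
and $N_j/x_jN_j$ embeds in $N_{j-1}$. The latter fact shows that $N_j$ is generated over $K[x_j]$ by at most $\nu_{j-1}$ elements. Since $N_j$ lives in degrees $0,\ldots,a_j$, we obtain
\begin{equation}\label{length}
\dim_K(N_j)_d\leq\nu_{j-1}\ \text{ for all }d,\qquad\nu_j\leq(a_j+1)\nu_{j-1}.
\end{equation}
By \eqref{sat}, $a_j$ is the larger of $a_{j-1}$ and the top degree of $N_j$. In particular $a_j=a_{j-1}$ if $N_j=0$.

Let $F$ be the minimal resolution of $S/I$, and consider $C=F\otimes_SS_j$. We have $H_0(C)=Q_j$. The higher homology of $C$ is the Koszul homology of $x_n,\ldots,x_{j+1}$ on $S/I$, which has finite length by the choice of coordinates. So Theorem \ref{Tail} applies whenever $N_j\neq0$. Its first part gives $a_j=r$ for $j\leq k$, and then $\nu_k\leq(r+1)^k$ by \eqref{length}.

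Now let $j>k$ and $N_j\neq0$. Put $e=\lfloor k\nu_{j-1}^{1/k}\rfloor\geq1$, so that
\[
\binom{e+k}{k}\geq\Bigl(1+\frac ek\Bigr)^k>\nu_{j-1}.
\]
Apply the second part of Theorem \ref{Tail} with $a=a_{j-1}$. In view of \eqref{length}, our $e$ must lie outside the range given there. Hence
\begin{equation}\label{step}
a_j\leq a_{j-1}+(n-k)\,k\,\nu_{j-1}^{1/k}.
\end{equation}
This also holds when $N_j=0$.

It remains to solve the recursion. For $j\geq k$ let $u_j=(n^3(r+1))^{(1+1/k)^{j-k}}$, an increasing sequence. We claim that
\[
n^3\nu_j^{1/k}\leq u_j\quad\text{and}\quad a_{j+1}+1\leq u_j\qquad(k\leq j\leq n-1).
\]
The first inequality holds for $j=k$. If it holds for $k,\ldots,j$, then \eqref{step} gives
\[
a_{j+1}+1\leq r+1+(n-k)k\sum_{i=k}^{j}\nu_i^{1/k}\leq\frac{1+k(n-k)^2}{n^3}\,u_j\leq u_j.
\]
Then \eqref{length} gives $n^3\nu_{j+1}^{1/k}\leq u_j^{1/k}u_j=u_{j+1}$, which completes the induction. Finally, $\reg(S/I)\leq a_n<u_{n-1}$.
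\end{proof}

\subsection{Proof of Theorem \ref{Lower}}

To pass from modules to ideals we use Ullery's construction \cite{Ul}, preceded by the substitution $x_i\mapsto x_i^d$.

\begin{Lemma}\label{Designer}
Let $W$ be a module over $R=K[x_1,\ldots,x_m]$, minimally generated by $b$ elements of degree $0$. Suppose that $t_i(W)\leq i$ for $i\leq k$, and that $W$ has a nonzero socle element of degree $\delta$. Let $c,d\geq1$ satisfy $\binom{d+c-1}{c-1}\geq b$, and put $n=m+c$. Then there is a nonzero proper homogeneous ideal $I$ of $S=R[y_1,\ldots,y_c]$ with
\[
t_i\leq(i+1)d\quad(1\leq i\leq k),\qquad t_n\geq d(\delta+m+1)+c.
\]
In particular $\reg(S/I)\geq t_n-n\geq d\delta$. If $d=1$ and $c=b$, then $I$ contains no nonzero linear form.
\end{Lemma}

\begin{proof}
Let $W'$ be the base change of $W$ along the flat map $R\to R$ with $x_i\mapsto x_i^d$. This multiplies every degree in the minimal resolution by $d$. Regard $W'$ as an $S$-module killed by $J=(y_1,\ldots,y_c)$. Its minimal resolution over $S$ is obtained by tensoring with the Koszul complex on the $y_i$. Since $t_m(W)\geq\delta+m$, over $S$ we have $t_i(W')\leq di$ for $i\leq k$, and $t_n(W')\geq d(\delta+m)+c$.

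The $R$-module $J^d/J^{d+1}$ is free on $\binom{d+c-1}{c-1}$ generators of degree $d$. So there is an $S$-linear surjection $J^d\to W'(-d)$. Let $I$ be its kernel. Then
\[
0\to W'(-d)\to S/I\to S/J^d\to0
\]
is exact. The upper bounds follow because $t_i(S/J^d)\leq d+i-1$. The lower bound follows because $\Tor_n^S(-,K)$ is left exact. If $d=1$ and $c=b$, the surjection is bijective in degree $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lower}]
Put $m=\ell(k+1)$ and $c=n-m\geq2$, and let $\theta=1+2^{\ell-1}(c-1)/k$ be the right side of \eqref{lowereq}. For large $s$, apply Lemma \ref{Designer} to the module of Theorem \ref{Modules}, with
\[
d=\left\lceil\bigl((c-1)!\,(4k+4)^{k\ell}s^k\bigr)^{1/(c-1)}\right\rceil.
\]
This is permitted because $\binom{d+c-1}{c-1}\geq d^{c-1}/(c-1)!$. We obtain ideals with
\begin{equation}\label{family}
\tau_k\leq(k+1)d,\qquad\reg(S/I)\geq t_n-n\geq d\,(s^{2^{\ell-1}}-k-2)\geq\kappa\,d^{\,\theta},
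\end{equation}
where $\kappa>0$ does not depend on $s$. Letting $s\to\infty$ proves \eqref{lowereq}.

Set $x=(n-k-2)/(k+1)>0$. Then \eqref{lowereq} implies that $\rho(n,k)\geq1+2^i(x-i)$ for all integers $0\leq i<x$. If $x<1$, take $i=0$ to get $\rho(n,k)\geq1+x\geq2^x$. If $x\geq1$, take $i=\lfloor x\rfloor-1$. Since $y\geq2^{y-1}$ for $1\leq y\leq2$, we get $\rho(n,k)\geq1+2^{x-1}\geq2^{x/2}$. As $n-k-2\geq(n-k)/3$ and $k+1\leq2k$, in both cases
\[
\log\rho(n,k)\geq\frac{x\log2}{2}\geq\frac{\log2}{12}\cdot\frac{n-k}{k}\geq\frac{n-k}{18k}.
\]
On the other hand, Theorem \ref{Upper} gives $\log\rho(n,k)\leq(n-k-1)\log(1+1/k)\leq(n-k)/k$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{Fraction}]
Suppose that $k=k(n)\geq\epsilon n$ for all $n$. If $\operatorname{pd}(S/I)<k$, then $\reg(S/I)\leq\tau_k$. Otherwise $\tau_k\geq k\geq\epsilon n$, and Theorem \ref{Upper} gives $\reg(S/I)\leq(\epsilon^{-3}\tau_k^4)^{\lceil\exp(1/\epsilon)\rceil}$. Conversely, if $f$ exists, then $\rho(n,k(n))\leq\deg f$ for all $n$. By Theorem \ref{Lower}, the ratio $n/k(n)$ is bounded over those $n$ with $n\geq k(n)+3$. For the other $n$ it is at most $3$.
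\end{proof}

\begin{proof}[Proof of Corollary \ref{Convexity}]
Take $k=n-3$ and $\ell=1$ in \eqref{family}. Then $t_p+t_{n-p}\leq2(k+1)d$, while $t_n\geq\kappa\,d^{1+1/k}$.
\end{proof}

\begin{Example}
Weak convexity already fails for an ideal built from Example \ref{Model}. Take $k=L=3$, so that $W$ has $20$ generators, and apply Lemma \ref{Designer} with $c=2$ and $d=19$. The resulting ideal in six variables has $t_3\leq76$ and $t_6\geq154$.
\end{Example}

\begin{proof}[Proof of Corollary \ref{Quadrics}]
If $k\geq n$, then $g(n,k)=1$. Otherwise (1) and (2) are Theorems \ref{MoreThanHalf} and \ref{Upper} with $r=1$; for (1), note that $n(n^{1/(2\epsilon n)}-1)=O(\log n)$.

For (3), take $s=k+2$ in Theorem \ref{Modules}, and apply Lemma \ref{Designer} with $d=1$ and $c=b$. We get an ideal with property $N_k$ and $\reg(S/I)\geq3^{2^{\ell-1}}-k-2$. It involves at most $A^\ell$ variables, where $A\geq2$ depends only on $k$. Given a large $n$, choose $\ell=\lfloor\log_An\rfloor$ and adjoin unused variables. Any $\eta$ with $0<\eta<\log_A2$ will do.
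\end{proof}

\section{Proof of Theorem \ref{Tail}}\label{ProofTail}

If $N$ ends too thinly, then the lowest element of its dual is killed by a long regular sequence of low degree. Such a sequence lets us move that element from step $j$ of the complex to step $k$, where there is no room for it. Regular sequences in the annihilator of a module are used in a similar way in \cite{EHU,Mc21}.

Let $X=\Hom_T(C,T(-j))$, a cochain complex of free modules, and write $(-)^\vee$ for the graded $K$-dual.

\begin{Lemma}\label{Duality}
For $p\leq j$ we have $H^p(X)\cong H^{j-p}_\mm(Q)^\vee$.
\end{Lemma}

\begin{proof}
Consider the spectral sequence $\Ext^p_T(H_q(C),T(-j))\Rightarrow H^{p+q}(X)$. For $q>0$ the module $H_q(C)$ has finite length, so its only nonzero term has $p=j$. All terms with $p>j$ vanish, so the sequence degenerates. Thus $H^p(X)\cong\Ext^p_T(Q,T(-j))$ for $p\leq j$, and local duality finishes the proof.
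\end{proof}

In particular $H^j(X)\cong N^\vee$, whose lowest degree is $-z$.

\begin{Lemma}\label{Descent}
Assume that $\reg(Q/N)\leq a$. Let $f_1,\ldots,f_c$ be a regular sequence of forms of degree $e\geq1$ in $T$, and put $X_i=X/(f_1,\ldots,f_i)X$. For $0\leq i\leq c$ there is a $T$-linear map $\partial_i\colon H^{j-i}(X_i)\to N^\vee(-ie)$ such that the following hold in each degree $d\leq-a$:
\begin{enumerate}
\item $H^p(X_i)_d=0$ for $p<j-i$;
\item $\partial_i$ is injective, and its image consists of the elements killed by $f_1,\ldots,f_i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $q\geq1$, the module $H^q_\mm(Q)=H^q_\mm(Q/N)$ vanishes in degrees $\geq a$. So the case $i=0$ is Lemma \ref{Duality}.

For $i\geq1$, multiplication by $f_i$ gives an exact sequence $0\to X_{i-1}(-e)\to X_{i-1}\to X_i\to0$, and hence exact sequences
\[
H^p(X_{i-1})_d\to H^p(X_i)_d\to H^{p+1}(X_{i-1})_{d-e}\xrightarrow{\ f_i\ }H^{p+1}(X_{i-1})_d.
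\]
Let $d\leq-a$. If $p<j-i$, the first and third terms vanish by induction, which proves (1). If $p=j-i$, the first term still vanishes. The connecting map then identifies $H^{j-i}(X_i)_d$ with the kernel of $f_i$ on $H^{j-i+1}(X_{i-1})_{d-e}$. Let $\partial_i$ be the connecting map followed by $\partial_{i-1}$. Since $\partial_{i-1}$ satisfies (2) in both of the degrees $d-e$ and $d$, it maps this kernel isomorphically onto the space of elements of $(N^\vee)_{d-ie}$ killed by $f_1,\ldots,f_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tail}]
Under the hypothesis of (1), the module $X^j$ lives in degrees $\geq-a$. So does its subquotient $N^\vee$, and therefore $z\leq a$.

For (2), put $c=j-k$. Suppose that $e\geq1$ satisfies $ce\leq z-a$, but that $\dim_KN_{z-e}<\binom{e+k}{k}$. Choose a nonzero $\xi\in(N^\vee)_{-z}$, and let $V\subset T_e$ be the space of forms that kill $\xi$. Then
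\[
\dim_KT_e/V\leq\dim_KN_{z-e}<\binom{e+k}{k}.
\]
So $T/(V)$ cannot contain a polynomial ring on $k+1$ linear forms. By Noether normalization, its Krull dimension is at most $k$. Thus $(V)$ has height at least $c$, and $c$ general elements $f_1,\ldots,f_c$ of $V$ form a regular sequence.

Put $d=ce-z\leq-a$. By Lemma \ref{Descent}, the element $\xi$ lifts to a nonzero class in $H^k(X_c)_d$. But $C_k$ is generated in degrees at most $a+k$, so $X^k$ and its quotient $X_c^k$ live in degrees $\geq c-a>-a$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{Modules}}\label{ProofModules}

We first construct a multigraded family of linear maps, each of maximal rank, whose cokernels are governed by a sum of unit fractions. In each multidegree we then take the $k$th tensor power of this two-term complex. By the maximal rank property, the result is exact except at its two ends. This use of the K\"unneth formula is modeled on the construction of supernatural bundles by Eisenbud and Schreyer \cite{ES}.

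We need three facts about a line bundle $\mathcal L$ on an abelian variety of dimension $g$ \cite[\S16]{Mu}. First, $\chi(\mathcal L)=c_1(\mathcal L)^g/g!$. Second, if $\chi(\mathcal L)\neq0$, then exactly one cohomology group of $\mathcal L$ is nonzero. Third, if $\mathcal L$ is ample, then it has no higher cohomology.

\medskip
\noindent\textbf{Notation.} Let $E$ be an elliptic curve and $\Theta$ a line bundle of degree $2$ on $E$. Let $Z=E^\ell$, and let $\sigma\colon Z\to E$ be the sum map. For $\alpha\in\mathbb Z_{>0}^\ell$ and $P\in\Pic^0(Z)$, put
\[
\Theta_\alpha=\Theta^{\alpha_1}\boxtimes\cdots\boxtimes\Theta^{\alpha_\ell},\qquad\mathcal L_\alpha=\Theta_\alpha\otimes\sigma^*\Theta^{-s}\otimes P.
\]
Two sections of $\Theta^s$ without a common zero give an exact sequence $0\to\Theta^{-s}\to\OO_E^{\oplus2}\to\Theta^s\to0$. Pulling it back, we see that the complex
\[
\mathcal U=\bigl[P^{\oplus2}\to P\otimes\sigma^*\Theta^s\bigr],
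\]
placed in cohomological degrees $0$ and $1$, is a resolution of $P\otimes\sigma^*\Theta^{-s}$. Let $U_\alpha=[U^0_\alpha\to U^1_\alpha]$ be the complex of global sections of $\mathcal U\otimes\Theta_\alpha$.

\begin{Lemma}\label{Natural}
For a general $P$ and every $\alpha\in\mathbb Z_{>0}^\ell$, the map $U^0_\alpha\to U^1_\alpha$ is injective or surjective, and its cokernel has dimension
\[
\max\Bigl\{0,\ 2^\ell\alpha_1\cdots\alpha_\ell\Bigl(\frac s{\alpha_1}+\cdots+\frac s{\alpha_\ell}-1\Bigr)\Bigr\}.
\]
\end{Lemma}

\begin{proof}
The terms of $\mathcal U\otimes\Theta_\alpha$ are sums of ample line bundles. So the kernel and cokernel of the map are $H^0(\mathcal L_\alpha)$ and $H^1(\mathcal L_\alpha)$, and $\mathcal L_\alpha$ has no other cohomology. The fibers of the $\ell$ projections and of $\sigma$ give $\ell+1$ divisor classes on $Z$. Each has square numerically zero, and any $\ell$ distinct ones have intersection number $1$. Therefore
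\[
\chi(\mathcal L_\alpha)=2^\ell\alpha_1\cdots\alpha_\ell\Bigl(1-\sum_i\frac s{\alpha_i}\Bigr).
\]
This proves the lemma, for every $P$, whenever $\sum1/\alpha_i\neq1/s$.

A positive rational number is a sum of $\ell$ unit fractions in only finitely many ways, as one sees by bounding the smallest denominator and using induction on $\ell$. So it suffices to fix $\alpha$ with $\sum1/\alpha_i=1/s$ and show that $H^0(\mathcal L_\alpha)=0$ for general $P$. Then $H^1(\mathcal L_\alpha)=0$ as well, since $\chi(\mathcal L_\alpha)=0$.

Let $w=\alpha_1\cdots\alpha_\ell$ and $w_i=w/\alpha_i$, and define $\iota\colon E\to Z$ by $\iota(v)=(w_1v,\ldots,w_\ell v)$. The pullback of $\mathcal L_\alpha$ along any translate of $\iota$ has degree
\[
2\sum\alpha_iw_i^2-2s\Bigl(\sum w_i\Bigr)^2=\frac{2w^2}{s}-\frac{2w^2}{s}=0.
\]
If $\mathcal L_\alpha$ has a nonzero section, its pullback along a general translate is therefore trivial. Suppose this happens for both $P$ and $P'$. Since elements of $\Pic^0(Z)$ are translation invariant, $\iota^*(P'\otimes P^{-1})$ is trivial. So the bad choices of $P$ lie in one coset of the kernel of $\iota^*\colon\Pic^0(E)^\ell\to\Pic^0(E)$. This map sends $(P_i)$ to $\bigotimes P_i^{w_i}$, so its kernel is a proper closed subgroup.
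\end{proof}

Let $\PP=(\PP^k)^\ell$, and let $R$ be its multihomogeneous coordinate ring. This is a polynomial ring in $\ell(k+1)$ variables, which we grade by total degree when speaking of $t_i$. The next lemma is standard, but we include the proof.

\begin{Lemma}\label{Linear}
Let $\mathcal G$ be a coherent sheaf on $\PP$ such that $\mathcal G(\beta)$ has no higher cohomology whenever all $\beta_h\geq-k$. Then $G=\bigoplus_{\beta\geq0}H^0(\mathcal G(\beta))$ is a finitely generated $R$-module with $t_i(G)\leq i$ for all $i$.
\end{Lemma}

\begin{proof}
Let $V=H^0(\OO_{\PP^k}(1))$. For every $u\geq0$, the Koszul complex on $\PP^k$ gives an exact sequence
\[
0\to\Omega^u(u)\to\textstyle\bigwedge^uV\otimes\OO\to\cdots\to V\otimes\OO(u-1)\to\OO(u)\to0.
\]
Given $\beta\geq0$, take the exterior tensor product of these right resolutions for $u=\beta_1,\ldots,\beta_\ell$, and tensor with $\mathcal G$. We obtain a right resolution of
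\[
\mathcal G_\beta=\mathcal G\otimes\bigl(\Omega^{\beta_1}(\beta_1)\boxtimes\cdots\boxtimes\Omega^{\beta_\ell}(\beta_\ell)\bigr)
\]
by sheaves without higher cohomology. Its complex of global sections is the multidegree $\beta$ part of the Koszul complex of $G$. Hence $\Tor_i^R(G,K)_\beta\cong H^{|\beta|-i}(\mathcal G_\beta)$.

The bundle $\Omega^u(u)$ is $\OO$ for $u=0$ and is zero for $u>k$. For $1\leq u\leq k$, the other half of the Koszul complex is a finite left resolution of it by sums of $\OO(-1),\ldots,\OO(-k)$. So $\mathcal G_\beta$ has a finite left resolution by sheaves without higher cohomology, and it has none itself. Thus $\Tor_i^R(G,K)_\beta=0$ for $|\beta|>i$. The case $i=0$ gives finite generation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Modules}]
Fix $P$ as in Lemma \ref{Natural}, and identify $Z^k$ with $(E^k)^\ell$ by regrouping the factors. The bundle $\Theta^{\boxtimes k}$ on $E^k$ is ample and globally generated, so $k+1$ general sections define a finite map $E^k\to\PP^k$. The product of $\ell$ copies of this map is a finite map $\varphi\colon Z^k\to\PP$ with $\varphi^*\OO(\alpha)=\Theta_\alpha^{\boxtimes k}$.

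Put $\alpha^0=(k+1,\ldots,k+1)$. Taking global sections term by term, define a complex of $R$-modules $G^0\to\cdots\to G^k$ by
\[
G=\bigoplus_{\alpha\geq\alpha^0}\Gamma\bigl(Z^k,\ \mathcal U^{\boxtimes k}\otimes\varphi^*\OO(\alpha)\bigr)=\bigoplus_{\alpha\geq\alpha^0}U_\alpha^{\otimes k}.
\]
The summand indexed by $\alpha$ is placed in multidegree $\alpha-\alpha^0$. By Lemma \ref{Natural}, each $U_\alpha$ has cohomology in at most one of the degrees $0$ and $1$. So $U_\alpha^{\otimes k}$ has cohomology only in degree $0$ or degree $k$. We obtain an exact sequence
\[
G^0\to G^1\to\cdots\to G^k\to W\to0,\qquad W=\bigoplus_{\alpha\geq\alpha^0}H^1(U_\alpha)^{\otimes k}.
\]
The summand of $W$ indexed by $\alpha$ is nonzero exactly when $\sum1/\alpha_i>1/s$.

\emph{The first $k$ steps.} Each term of $\mathcal U^{\boxtimes k}$ is a sum of nef line bundles, and these become ample after twisting by $\varphi^*\OO(\alpha)$ with all $\alpha_i\geq1$. Hence Lemma \ref{Linear} applies to their direct images twisted by $\OO(\alpha^0)$. This gives $t_i(G^p)\leq i$ for all $i$ and $p$.

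Let $Y_0=W$, and for $1\leq p\leq k$ let $Y_p$ be the image of $G^{k-p}\to G^{k-p+1}$. Each $Y_p$ is generated in degree $0$. For $p<k$ there is an exact sequence
\[
0\to Y_{p+1}\to G^{k-p}\to Y_p\to0,
\]
so $t_i(Y_p)\leq\max\{i,\,t_{i-1}(Y_{p+1})\}$. By descending induction on $p$, we have $t_i(Y_p)\leq i$ for $i\leq k-p$. The case $p=0$ is assertion (2).

\emph{The generators.} The module $W$ is generated by the summand indexed by $\alpha^0$. By Lemma \ref{Natural}, its dimension is at most $\bigl((2k+2)^\ell\,\ell s\bigr)^k\leq(4k+4)^{k\ell}s^k$. This is assertion (1).

\emph{The socle.} Following Sylvester's expansion into unit fractions, set $q_1=s$ and $q_{i+1}=q_i(q_i+1)$. Then $q_\ell\geq s^{2^{\ell-1}}$ and $1/(q_i+1)=1/q_i-1/q_{i+1}$. Let
\[
\gamma=(q_1+1,\ \ldots,\ q_{\ell-1}+1,\ q_\ell-1).
\]
Since $s\geq k+2$, we have $k+1\leq\gamma_i\leq\gamma_\ell$ for all $i$. The sum of the reciprocals telescopes:
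\[
\sum_i\frac1{\gamma_i}=\frac1s-\frac1{q_\ell}+\frac1{q_\ell-1}=\frac1s+\frac1{\gamma_\ell(\gamma_\ell+1)}.
\]
So the summand of $W$ indexed by $\gamma$ is nonzero. Increasing $\gamma_i$ by one lowers this sum by
\[
\frac1{\gamma_i(\gamma_i+1)}\geq\frac1{\gamma_\ell(\gamma_\ell+1)},
\]
which brings it to at most $1/s$. Hence every variable of $R$ kills the summand indexed by $\gamma$. Its degree is
\[
|\gamma-\alpha^0|\geq\gamma_\ell-k-1\geq s^{2^{\ell-1}}-k-2,
\]
which proves assertion (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} D. Bayer and D. Mumford, \emph{What can be computed in algebraic geometry?}, Computational Algebraic Geometry and Commutative Algebra (Cortona, 1991), Cambridge Univ. Press, 1993.

\bibitem{BSt} D. Bayer and M. Stillman, \emph{On the complexity of computing syzygies}, J. Symbolic Comput. \textbf{6} (1988).

\bibitem{BS} M. Boij and J. S\"oderberg, \emph{Betti numbers of graded modules and the multiplicity conjecture in the non-Cohen-Macaulay case}, Algebra Number Theory \textbf{6} (2012).

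\bibitem{BW} A. Boocher and D. Wigglesworth, \emph{Large lower bounds for the Betti numbers of graded modules with low regularity}, arXiv:1903.12503.

\bibitem{CS} G. Caviglia and E. Sbarra, \emph{Characteristic-free bounds for the Castelnuovo-Mumford regularity}, Compos. Math. \textbf{141} (2005).

\bibitem{CKV} A. Constantinescu, T. Kahle and M. Varbaro, \emph{Linear syzygies, flag complexes, and regularity}, Collect. Math. \textbf{67} (2016).

\bibitem{DHS} H. Dao, C. Huneke and J. Schweig, \emph{Bounds on the regularity and projective dimension of ideals associated to graphs}, J. Algebraic Combin. \textbf{38} (2013).

\bibitem{EHU} D. Eisenbud, C. Huneke and B. Ulrich, \emph{The regularity of Tor and graded Betti numbers}, Amer. J. Math. \textbf{128} (2006).

\bibitem{ES} D. Eisenbud and F.-O. Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009).

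\bibitem{Er} D. Erman, \emph{A special case of the Buchsbaum-Eisenbud-Horrocks rank conjecture}, Math. Res. Lett. \textbf{17} (2010).

\bibitem{MM} E. Mayr and A. Meyer, \emph{The complexity of the word problems for commutative semigroups and polynomial ideals}, Adv. Math. \textbf{46} (1982).

\bibitem{Mc12} J. McCullough, \emph{A polynomial bound on the regularity of an ideal in terms of half of the syzygies}, Math. Res. Lett. \textbf{19} (2012).

\bibitem{Mc21} J. McCullough, \emph{On the maximal graded shifts of ideals and modules}, J. Algebra \textbf{571} (2021).

\bibitem{McS} J. McCullough, \emph{Subadditivity of syzygies of ideals and related problems}, Commutative Algebra (I. Peeva, ed.), Springer, 2021.

\bibitem{Mu} D. Mumford, \emph{Abelian Varieties}, Oxford Univ. Press, 1970.

\bibitem{Ul} B. Ullery, \emph{Designer ideals with high regularity}, Math. Res. Lett. \textbf{21} (2014).

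\bibitem{Yap} C. K. Yap, \emph{A new lower bound construction for commutative Thue systems with applications}, J. Symbolic Comput. \textbf{12} (1991).

\end{thebibliography}
\end{document}
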